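\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pm}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Strong approximate transitivity and Poisson boundaries]{Strong approximate transitivity and the characterization of Poisson boundaries}
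\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonsingular action of a locally compact second countable group is the Poisson boundary of an admissible random walk if and only if it is amenable and strongly approximately transitive. We also characterize the boundaries of symmetric random walks, and we find all product measures on $\{0,1\}^{\N}$ for which the action of the finite permutations is a Poisson boundary.
\end{abstract}

\maketitle

\section*{Introduction}

Approximate transitivity (AT) was isolated by Connes and Woods \cite{CW1} as the property of the flow of weights that singles out the ITPFI factors. It also has a probabilistic meaning. By \cite{CW2}, if the step distribution of a random walk on a group $G$ is allowed to change with time, then the boundary of the walk is an amenable AT $G$-space. Elliott and Giordano \cite{EG2} proved that every amenable AT $G$-space arises in this way (see also \cite{GH}), while general amenable actions are the boundaries of matrix-valued walks \cite{EG1,AEG}. Concrete examples were given by Baker, Giordano and Munteanu \cite{BGM}. They established AT for the action of the group $S_\infty$ of finite permutations on $\{0,1\}^\N$, for a large class of product measures.

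These theorems leave aside the classical case, Furstenberg's Poisson boundary \cite{F1}, in which all steps have the same distribution. Here two necessary conditions have long been known. The action on a Poisson boundary is amenable, by Zimmer \cite{Z1}, and it has a strong form of AT, by Jaworski \cite{J1,J2}. In the opposite direction, particular spaces have been realized as Poisson boundaries, each by a method of its own. For the one-point space of an amenable group this is Furstenberg's conjecture, proved by Kaimanovich and Vershik \cite{KV} and by Rosenblatt \cite{R}. For lattices acting on flag manifolds it is the discretization theorem of Furstenberg \cite{F2}, extended by Lyons and Sullivan \cite{LS}. Connell and Muchnik \cite{CM} treated quasiconformal measures on boundaries of hyperbolic spaces. We know of no general converse in the literature.

Throughout the paper $G$ is a locally compact second countable group. A \emph{$G$-space} $(X,\rho)$ is a standard Borel space with a Borel action of $G$ and a quasi-invariant probability measure $\rho$, and isomorphisms are only required to preserve the measure class. We write $g\rho(A)=\rho(g^{-1}A)$. A probability measure on $G$ is \emph{admissible} if it is absolutely continuous with respect to Haar measure and its support generates $G$ as a semigroup.

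\begin{definition*}[\cite{J1,J2}]
A $G$-space $(X,\rho)$ is \emph{strongly approximately transitive} (SAT) if for every Borel set $A$ with $\rho(A)>0$ and every $\eps>0$ there is $g\in G$ with $g\rho(A)>1-\eps$.
\end{definition*}

Jaworski also allows $\rho$ not to be quasi-invariant, which accommodates walks that are not admissible. We do not consider those. In Section 2 we show that the two necessary conditions are sufficient.

\begin{theorem*}
A $G$-space is the Poisson boundary of an admissible probability measure on $G$ if and only if it is amenable and SAT.
\end{theorem*}

We also show that SAT alone characterizes the quotients of Poisson boundaries. In particular, every SAT action has a stationary measure in its measure class.

The step distribution is built as a series of increasingly invariant measures, an idea taken from \cite{KV,R}. We identify the boundary through its predual, as in the work of Willis \cite{W} on ideals of $L^1(G)$, and we use amenability in the spirit of the matrix-valued walks of \cite{EG1,AEG}. What has to be added is a way to solve the exact equation $\mu*\nu=\nu$ when the hypotheses give only approximations. We do this by letting $\nu$ move during the construction, and we control its motion by a resolvent identity.

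In Section 3 we determine which pairs of $G$-spaces are the boundaries of a walk and of its reflection, and hence which $G$-spaces are boundaries of symmetric walks. It follows that these classes of spaces are stable under passing to amenable quotients and under restriction to lattices. In Section 4 we decide when the action of $S_\infty$ on $\{0,1\}^\N$ is a Poisson boundary. We also show that the Poisson boundaries of one fixed group can have every type III associated flow.

\section{Preliminaries}

Let $(X,\rho)$ be a $G$-space. We regard $L^1(X)$ as the space of finite real measures that are absolutely continuous with respect to $\rho$. It carries the total variation norm, and its dual is $L^\infty(X)$. The probability measures in $L^1(X)$ form the set $\Pm(X)$. The notations $L^1(G)$ and $\Pm(G)$ refer in the same way to Haar measure.

The action of $G$ on $L^1(X)$ is isometric, and $g\mapsto g\xi$ is norm continuous for each $\xi\in L^1(X)$. For a finite measure $\sigma$ on $G$ we put $\sigma*\xi=\int g\xi\,d\sigma(g)$, so that $\|\sigma*\xi\|\le\|\sigma\|\,\|\xi\|$. The image of $\sigma$ under $g\mapsto g^{-1}$ is denoted by $\check\sigma$.

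Let $\mu$ be admissible, and let $w_t=g_1\cdots g_t$, where the $g_t$ are independent with law $\mu$. Let $H^\infty(\mu)$ be the space of bounded Borel functions on $G$ such that $h(g)=\int h(gk)\,d\mu(k)$ for all $g$. Such functions are continuous. For $\nu\in\Pm(X)$ and $\phi\in L^\infty(X)$ put
\[
P_\nu\phi(g)=\langle g\nu,\phi\rangle .
\]
Suppose that $\nu$ is equivalent to $\rho$ and \emph{stationary}, that is, $\mu*\nu=\nu$. Then $P_\nu$ takes values in $H^\infty(\mu)$, and $w_t\nu(A)$ is a bounded martingale for every Borel set $A$. The space $(X,\nu)$ is a \emph{$\mu$-boundary} if each of these martingales tends almost surely to $0$ or $1$. It is the \emph{Poisson boundary} of $\mu$ if $P_\nu$ is an isometry of $L^\infty(X)$ onto $H^\infty(\mu)$. The Poisson boundary exists and is unique up to isomorphism, and the $\mu$-boundaries are exactly its equivariant quotients (see \cite[Section 2]{BS}).

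We use Zimmer's amenability in its Reiter form (see \cite{AEG} and \cite[Sections 3.2 and 4.2]{AR}). The $G$-space $(X,\rho)$ is amenable if and only if there are Borel maps $x\mapsto\lambda_n^x$ from $X$ to $\Pm(G)$ such that
\begin{equation}\label{reiter}
\lim_{n\to\infty}\int_G\int_X\|g\lambda_n^x-\lambda_n^{gx}\|\,d\rho(x)\,d\sigma(g)=0
\qquad\text{for every }\sigma\in\Pm(G).
\end{equation}
Every action of an amenable group is amenable, and the restriction of an amenable action to a closed subgroup is amenable \cite[Section 4.3]{Z2}. The Poisson boundary of an admissible measure is amenable \cite{Z1}.

The next two lemmas put the hypotheses of the main theorem into the form in which they will be used. The first is essentially contained in \cite{J1,J2}.

\begin{lemma}\label{sat}
Let $(X,\rho)$ be SAT and let $\xi\in\Pm(X)$.
\begin{enumerate}
\item For every $\phi\in L^\infty(X)$ we have $\sup_g\langle g\xi,\phi\rangle=\esssup\phi$. In particular, $P_\xi$ is an isometry.
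\item For every $f\in\Pm(X)$ and $\eps>0$ there is $\tau\in\Pm(G)$, equivalent to Haar measure, with $\|\tau*\xi-f\|<\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c<\esssup\phi$ and $A=\{\phi>c\}$. Choose $g_n$ with $\rho(X\setminus g_n^{-1}A)\to0$. Since $\xi$ is absolutely continuous, $g_n\xi(A)\to1$, and so $\liminf\langle g_n\xi,\phi\rangle\ge c$. This proves the formula in (1). Applying it to $\pm\phi$ shows that $P_\xi$ is an isometry.

By (1), no element of $L^\infty(X)$ separates $f$ from the orbit of $\xi$. By the Hahn--Banach theorem, $\|\tau*\xi-f\|<\eps$ for some finitely supported probability measure $\tau$. The inequality persists if we spread the atoms of $\tau$ over small neighbourhoods and then mix in a small multiple of a probability measure equivalent to Haar measure.
\end{proof}

In particular, SAT depends only on the class of $\rho$.

\begin{lemma}\label{amen}
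Let $(X,\rho)$ be amenable, let $\Sigma\subset L^1(G)$ be finite, and let $\eps>0$. There are finitely many numbers $a_i>0$ with sum $1$, and measures $\kappa_i\in\Pm(G)$ and $f_i\in\Pm(X)$, such that
\begin{equation}\label{dec}
\Big\|\sum_i a_i\,\kappa_i*f_i-\rho\Big\|<\eps
\quad\text{and}\quad
\sum_i a_i\|\sigma*\kappa_i\|<\|\sigma*\rho\|+\eps\quad(\sigma\in\Sigma).
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=\lambda_n$ be one of the maps in \eqref{reiter}. For $\xi\in L^1(X)$, let $R\xi$ be the image of the measure $d\lambda^x(k)\,d\xi(x)$ under $(k,x)\mapsto(k,k^{-1}x)$. This map preserves the product of the Haar class and the class of $\rho$. Hence $R$ is a positive contraction from $L^1(X)$ to $L^1(G\times X)$.

Let $G$ act on $G\times X$ by left translation in the first coordinate only. The measures $gR\rho$ and $R(g\rho)$ are the images of $d(g\lambda^x)(k)\,d\rho(x)$ and $d\lambda^{gx}(k)\,d\rho(x)$ under one and the same map, namely $(k,x)\mapsto(k,k^{-1}gx)$. Therefore
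\[
\|\sigma*R\rho-R(\sigma*\rho)\|\le\int_G\int_X\|g\lambda^x-\lambda^{gx}\|\,d\rho(x)\,d|\sigma|(g).
\]
For large $n$, the probability measure $\Lambda=R\rho$ thus satisfies
\[
\|\sigma*\Lambda\|<\|\sigma*\rho\|+\eps\qquad(\sigma\in\Sigma).
\]

Let $(A_i)$ be a finite partition of $X$ into non-null sets. Put $f_i=\rho(\,\cdot\mid A_i)$ and write $\Lambda(\,\cdot\times A_i)=a_i\kappa_i$, omitting the indices with $a_i=0$. Since $a_i\,\sigma*\kappa_i=(\sigma*\Lambda)(\,\cdot\times A_i)$, we have $\sum_i a_i\|\sigma*\kappa_i\|\le\|\sigma*\Lambda\|$. This is the second inequality in \eqref{dec}.

By martingale convergence, the partition can be chosen so that
\[
\Big\|\sum_i a_i\,\kappa_i\otimes f_i-\Lambda\Big\|<\eps .
\]
The map $(k,y)\mapsto ky$ sends $\Lambda$ to $\rho$ and $\kappa_i\otimes f_i$ to $\kappa_i*f_i$. This gives the first inequality.
\end{proof}

\section{Main Result}

The theorem of the introduction is the second part of the following statement.

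\begin{theorem}\label{main}
Let $(X,\rho)$ be a $G$-space.
\begin{enumerate}
\item $X$ is a $\mu$-boundary for some admissible $\mu$ if and only if it is SAT.
\item $X$ is the Poisson boundary of some admissible $\mu$ if and only if it is amenable and SAT.
\end{enumerate}
In both cases $\mu$ can be chosen equivalent to Haar measure, with the stationary measure as close to $\rho$ in norm as we wish.
\end{theorem}

We first fix notation. Let $\eps>0$ and $\eps_n=2^{-n}\eps$. Let $(\sigma_j)_{j\ge1}$ be a dense sequence in $L^1(G)$. To a sequence $(\mu_n)_{n\ge1}$ in $\Pm(G)$ we attach the measures
\[
\mu=\sum_{k\ge1}2^{-k}\mu_k,\qquad
\eta_n=\sum_{k<n}2^{-k}\mu_k,\qquad
\zeta_n=2^{n-1}\sum_{k\ge n}2^{-k}\mu_k,
\]
\[
\theta_n=2^{1-n}\sum_{t\ge0}\eta_n^{*t},\qquad
\nu_n=\theta_n*\rho .
\]
Since $\|\eta_n\|=1-2^{1-n}$, the measures $\zeta_n$, $\theta_n$ and $\nu_n$ are probability measures. We have $\theta_1=\delta_e$, $\nu_1=\rho$ and $\nu_n\in\Pm(X)$. The point to keep in mind is that \emph{$\theta_n$ and $\nu_n$ depend only on $\mu_1,\dots,\mu_{n-1}$}.

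These measures have a simple meaning. Generate each step of the $\mu$-walk by first drawing an index $k$ with probability $2^{-k}$ and then sampling from $\mu_k$. Let $T_n$ be the first time at which an index $k\ge n$ is drawn. Then $w_{T_n-1}$ has law $\theta_n$, and $w_{T_n}$ has law $\theta_n*\zeta_n$.

The first lemma turns approximate equations into an exact one.

\begin{lemma}\label{stat}
Let $(X,\rho)$ be SAT. Suppose that each $\mu_n$ is equivalent to Haar measure and that
\begin{equation}\label{A}
\|\mu_n*\nu_n-\rho\|\le\eps_n\qquad(n\ge1).
\end{equation}
Then $\nu_n$ converges in norm to a $\mu$-stationary probability measure $\nu$ equivalent to $\rho$, and $\|\nu-\nu_n\|\le2\eps_n$. In particular, $\|\nu-\rho\|\le\eps$.
\end{lemma}

\begin{proof}
By the definition of $\theta_n$,
\begin{equation}\label{res}
\nu_n=2^{1-n}\rho+\eta_n*\nu_n .
\end{equation}
Subtract this from the same identity for $n+1$. As $\eta_{n+1}=\eta_n+2^{-n}\mu_n$, we obtain
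\[
\nu_{n+1}-\nu_n=2^{-n}(\mu_n*\nu_n-\rho)+\eta_{n+1}*(\nu_{n+1}-\nu_n).
\]
Since $\|\eta_{n+1}\|=1-2^{-n}$, it follows that
\[
\|\nu_{n+1}-\nu_n\|\le\|\mu_n*\nu_n-\rho\|\le\eps_n .
\]
So $\nu_n$ converges to some $\nu\in\Pm(X)$, and $\|\nu-\nu_n\|\le2\eps_n$. Letting $n\to\infty$ in \eqref{res} gives $\nu=\mu*\nu$.

Finally, suppose that $\nu(A)=0$. Then $\int g\nu(A)\,d\mu(g)=0$. The integrand is continuous and $\mu$ has full support, so $g\nu(A)=0$ for all $g$. By Lemma \ref{sat}(1), $\rho(A)=0$.
\end{proof}

The second lemma gives a condition under which there are no further harmonic functions.

\begin{lemma}\label{max}
In the setting of Lemma \ref{stat}, suppose also that
\begin{equation}\label{B}
\|\sigma_j*\theta_k*\mu_n\|\le\|\sigma_j*\nu_k\|+\eps_n\qquad(j\le n,\ k\le n).
\end{equation}
Then $(X,\nu)$ is the Poisson boundary of $\mu$.
\end{lemma}

\begin{proof}
By Lemma \ref{sat}(1), $P_\nu$ is an isometry. We must show that it is onto. Let $h\in H^\infty(\mu)$ with $\|h\|_\infty\le1$. For $\sigma\in L^1(G)$ we have
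\[
\langle\sigma,h\rangle=\langle\sigma*\mu,h\rangle
=2^{1-k}\langle\sigma*\zeta_k,h\rangle+\langle\sigma*\eta_k,h\rangle .
\]
Iterating this identity on its last term, and using $\|\eta_k\|<1$, we get
\[
\langle\sigma,h\rangle=\langle\sigma*\theta_k*\zeta_k,h\rangle .
\]
The measure $\zeta_k$ is a convex combination of the $\mu_n$ with $n\ge k$. Hence for $k\ge j$, \eqref{B} gives
\[
|\langle\sigma_j,h\rangle|\le\|\sigma_j*\theta_k*\zeta_k\|\le\|\sigma_j*\nu_k\|+\eps_k .
\]
Let $k\to\infty$. Since the $\sigma_j$ are dense, we find that
\[
|\langle\sigma,h\rangle|\le\|\sigma*\nu\|\qquad\text{for all }\sigma\in L^1(G).
\]
Thus $\sigma*\nu\mapsto\langle\sigma,h\rangle$ is a well defined bounded functional on a subspace of $L^1(X)$. Extend it to an element $\phi\in L^\infty(X)$. Then
\[
\langle\sigma,h\rangle=\langle\sigma*\nu,\phi\rangle=\langle\sigma,P_\nu\phi\rangle
\]
for all $\sigma\in L^1(G)$. Both $h$ and $P_\nu\phi$ are continuous, so $h=P_\nu\phi$.
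\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(X,\nu)$ be a $\mu$-boundary and let $\nu(A)>0$. The martingale $w_t\nu(A)$ has mean $\nu(A)$, so it tends to $1$ with positive probability. Hence $X$ is SAT. Together with Zimmer's theorem, this proves that the conditions in (1) and (2) are necessary.

\smallskip
\emph{Sufficiency in} (2). We choose the $\mu_n$ by induction. Suppose that $\mu_1,\dots,\mu_{n-1}$ have been chosen, so that $\theta_k$ and $\nu_k$ are defined for $k\le n$. Apply Lemma \ref{amen} with tolerance $\eps_n/2$ to the finite set
\[
\Sigma=\{\sigma_j*\theta_k: j,k\le n\}.
\]
This produces $a_i$, $\kappa_i$ and $f_i$. By Lemma \ref{sat}(2), there are $\tau_i\in\Pm(G)$, equivalent to Haar measure, with $\|\tau_i*\nu_n-f_i\|<\eps_n/2$. Put
\[
\mu_n=\sum_i a_i\,\kappa_i*\tau_i .
\]
This probability measure is equivalent to Haar measure, and
\[
\|\mu_n*\nu_n-\rho\|\le\sum_i a_i\|\tau_i*\nu_n-f_i\|+\Big\|\sum_i a_i\,\kappa_i*f_i-\rho\Big\|<\eps_n .
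\]
For $\sigma=\sigma_j*\theta_k\in\Sigma$ we have $\sigma*\rho=\sigma_j*\nu_k$, and
\[
\|\sigma*\mu_n\|\le\sum_i a_i\|\sigma*\kappa_i\|<\|\sigma*\rho\|+\eps_n .
\]
So \eqref{A} and \eqref{B} hold, and Lemmas \ref{stat} and \ref{max} finish the proof of (2).

\smallskip
\emph{Sufficiency in} (1). Let $(B_j)$ be a dense sequence in the measure algebra of $(X,\rho)$. Let $\psi(s)=s(1-s)$, which is concave and $1$-Lipschitz on $[0,1]$. Suppose that $\mu_1,\dots,\mu_{n-1}$ have been chosen. By martingale convergence and dominated convergence, there is a finite partition $(A_i)$ of $X$ into non-null sets such that
\begin{equation}\label{part}
\int_G\sum_i\rho(A_i)\,\psi\big(\rho(g^{-1}B_j\mid A_i)\big)\,d\theta_k(g)<\eps_n\qquad(j,k\le n).
\end{equation}
Choose $\tau_i$ by Lemma \ref{sat}(2) so that $\|\tau_i*\nu_n-\rho(\,\cdot\mid A_i)\|<\eps_n$, and put $\mu_n=\sum_i\rho(A_i)\tau_i$. Then \eqref{A} holds, and Lemma \ref{stat} gives a stationary measure $\nu$. For the measures $\tau_i$ of stage $n$ we have
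\[
\|\tau_i*\nu-\rho(\,\cdot\mid A_i)\|\le3\eps_n .
\]

Fix $j$ and put $u(g)=g\nu(B_j)$. For $n\ge k\ge j$, Jensen's inequality and \eqref{part} yield
\[
\int\psi(u)\,d(\theta_k*\mu_n)
\le\int_G\sum_i\rho(A_i)\,\psi\big((\tau_i*\nu)(g^{-1}B_j)\big)\,d\theta_k(g)\le4\eps_n .
\]
Averaging over $n\ge k$ gives $\E\,\psi(u(w_{T_k}))\le4\eps_k$. Now $\psi(u(w_t))$ is a bounded supermartingale for the filtration generated by the steps and their indices, and $T_k$ is a finite stopping time. Therefore
\[
\E\,\psi\Big(\lim_t u(w_t)\Big)\le4\eps_k
\]
for all $k\ge j$. So $w_t\nu(B_j)$ tends almost surely to $0$ or $1$. The same follows for every Borel set $B$, because $\E|w_t\nu(B)-w_t\nu(B_j)|\le\nu(B\triangle B_j)$. Hence $(X,\nu)$ is a $\mu$-boundary.
\end{proof}

\section{Generalizations}

A measure $\mu$ has a second boundary, that of the reflected measure $\check\mu$. We now determine which pairs of spaces occur in this way. The answer involves a two-sided form of SAT.

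\begin{definition}
A pair of $G$-spaces $(X_+,\rho_+)$, $(X_-,\rho_-)$ is \emph{jointly SAT} if for all non-null sets $A_\pm\subset X_\pm$ and every $\eps>0$ there is $g\in G$ with
\[
g\rho_+(A_+)>1-\eps\qquad\text{and}\qquad g^{-1}\rho_-(A_-)>1-\eps .
\]
A $G$-space $X$ is \emph{doubly SAT} if the pair $(X,X)$ is jointly SAT.
\end{definition}

As before, these properties depend only on the measure classes.

\begin{lemma}\label{sat2}
Let $(X_+,X_-)$ be jointly SAT, let $\xi_\pm,f_\pm\in\Pm(X_\pm)$, and let $\eps>0$. There is $\tau\in\Pm(G)$, equivalent to Haar measure, with
\[
\|\tau*\xi_+-f_+\|<\eps\qquad\text{and}\qquad\|\check\tau*\xi_--f_-\|<\eps .
\]
\end{lemma}

\begin{proof}
Let $\phi_\pm\in L^\infty(X_\pm)$. Apply the definition to sets on which $\phi_\pm$ are close to their essential suprema. As in Lemma \ref{sat}, this gives
\[
\sup_g\big(\langle g\xi_+,\phi_+\rangle+\langle g^{-1}\xi_-,\phi_-\rangle\big)=\esssup\phi_++\esssup\phi_- .
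\]
By the Hahn--Banach theorem in $L^1(X_+)\oplus L^1(X_-)$, the pair $(f_+,f_-)$ lies in the closed convex hull of the pairs $(g\xi_+,g^{-1}\xi_-)$. The resulting finitely supported measure is smoothed as in Lemma \ref{sat}.
\end{proof}

The next proposition, with $H=G$, shows that the new condition is necessary.

\begin{proposition}\label{nec}
Let $\mu$ be admissible, let $(X_+,\nu_+)$ be a $\mu$-boundary, and let $(X_-,\nu_-)$ be a $\check\mu$-boundary. Let $H$ be a closed subgroup of $G$ such that $Y=H\backslash G$ carries a $G$-invariant probability measure $m$. Then $(X_+,X_-)$ is jointly SAT for the action of $H$.
\end{proposition}

\begin{proof}
Let $s\colon Y\to G$ be a Borel section. On $\Omega=(G^\Z\times Y,\mu^{\otimes\Z}\otimes m)$ consider the measure preserving transformation
\[
S\big((g_t),y\big)=\big((g_{t+1}),\,yg_1\big).
\]
A subset of $Y$ that is invariant modulo null sets under $\mu$-almost every element is invariant under $G$, hence null or conull. By Kakutani's random ergodic theorem \cite{Kak}, the one-sided skew product is ergodic. So is $S$, which is its natural extension.

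Let $A_\pm\subset X_\pm$ be non-null, and consider the events
\begin{align*}
E_+&=\{\,s(y)\,g_1g_2\cdots g_t\,\nu_+(A_+)\to1\text{ as }t\to\infty\,\},\\
E_-&=\{\,s(y)\,g_0^{-1}g_{-1}^{-1}\cdots g_{1-t}^{-1}\,\nu_-(A_-)\to1\text{ as }t\to\infty\,\}.
\end{align*}
Given $y$, the event $E_\pm$ has probability $\nu_\pm(s(y)^{-1}A_\pm)>0$. By Egorov's theorem, we may shrink $E_\pm$ to sets of positive probability on which the convergence is uniform and $s(y)$ stays in a compact set $K\subset G$.

By ergodicity, $E_+\cap S^{-t}E_-$ is nonempty for arbitrarily large $t$. For a point of this set put $k=s(y)$ and $k'=s(yg_1\cdots g_t)$. Then $k,k'\in K$, and
\[
\gamma=k\,g_1\cdots g_t\,k'^{-1}\in H .
\]
As $t\to\infty$ along these times,
\[
\gamma k'\nu_+(A_+)=kg_1\cdots g_t\nu_+(A_+)\to1,\qquad
\gamma^{-1}k\nu_-(A_-)=k'g_t^{-1}\cdots g_1^{-1}\nu_-(A_-)\to1 .
\]

It remains to remove $k$ and $k'$. The set $\{c^{-1}\nu_\pm:c\in K\}$ is norm compact, hence uniformly absolutely continuous with respect to $\nu_\pm$. Also $\nu_\pm(B)=(c^{-1}\nu_\pm)(c^{-1}B)$. So if $c\nu_\pm(B)=\nu_\pm(c^{-1}B)$ is small for some $c\in K$, then $\nu_\pm(B)$ is small, uniformly in $c$ and $B$. Taking for $B$ the complements of $\gamma^{-1}A_+$ and of $\gamma A_-$, we get $\gamma\nu_+(A_+)\to1$ and $\gamma^{-1}\nu_-(A_-)\to1$.
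\end{proof}

\begin{theorem}\label{pair}
Let $(X_+,\rho_+)$ and $(X_-,\rho_-)$ be $G$-spaces. The following are equivalent.
\begin{enumerate}
\item There is an admissible $\mu$ such that $X_+$ is the Poisson boundary of $\mu$ and $X_-$ is the Poisson boundary of $\check\mu$.
\item Both spaces are amenable, and the pair is jointly SAT.
\end{enumerate}
Moreover, a $G$-space is the Poisson boundary of a symmetric admissible measure if and only if it is amenable and doubly SAT.
\end{theorem}

\begin{proof}
Necessity in both statements follows from Zimmer's theorem and Proposition \ref{nec}.

Assume (2). We construct $(\mu_n)$ so that \eqref{A} and \eqref{B} hold for $(\mu_n)$ on $X_+$ and for $(\check\mu_n)$ on $X_-$. The measures $\theta_k$ of the second sequence are the reflections $\check\theta_k$ of those of the first. Accordingly, put $\nu_n^+=\theta_n*\rho_+$ and $\nu_n^-=\check\theta_n*\rho_-$.

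Suppose that $\mu_1,\dots,\mu_{n-1}$ have been chosen. Apply Lemma \ref{amen}, with tolerance $\eps_n/2$, to $X_+$ and the set $\{\sigma_j*\theta_k:j,k\le n\}$. Apply it also to $X_-$ and the set $\{\sigma_j*\check\theta_k:j,k\le n\}$. Denote the results by $(a_i^+,\kappa_i^+,f_i^+)$ and $(a_l^-,\kappa_l^-,f_l^-)$. For each pair $(i,l)$, Lemma \ref{sat2} gives $\tau_{il}$, equivalent to Haar measure, with
\[
\|\tau_{il}*(\check\kappa_l^-*\nu_n^+)-f_i^+\|<\frac{\eps_n}2,\qquad
\|\check\tau_{il}*(\check\kappa_i^+*\nu_n^-)-f_l^-\|<\frac{\eps_n}2 .
\]
Put
\[
\mu_n=\sum_{i,l}a_i^+a_l^-\;\kappa_i^+*\tau_{il}*\check\kappa_l^-,
\qquad\text{so that}\qquad
\check\mu_n=\sum_{i,l}a_i^+a_l^-\;\kappa_l^-*\check\tau_{il}*\check\kappa_i^+ .
\]
Then $\mu_n*\nu_n^+$ is within $\eps_n/2$ of $\sum_i a_i^+\kappa_i^+*f_i^+$, hence within $\eps_n$ of $\rho_+$. Also
\[
\|\sigma*\mu_n\|\le\sum_i a_i^+\|\sigma*\kappa_i^+\|
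\]
for every $\sigma\in L^1(G)$. This gives \eqref{A} and \eqref{B} on $X_+$. The formula for $\check\mu_n$ gives them on $X_-$ in the same way. Each of the two spaces is SAT, so Lemmas \ref{stat} and \ref{max} prove (1).

Finally, let $(X_+,\rho_+)=(X_-,\rho_-)$. If $\mu_1,\dots,\mu_{n-1}$ are symmetric, then $\check\theta_k=\theta_k$ for $k\le n$. So the measures $\mu_n$ and $\check\mu_n$ just constructed satisfy the same inequalities \eqref{A} and \eqref{B}. These inequalities are convex conditions on $\mu_n$. We may therefore replace $\mu_n$ by $\frac12(\mu_n+\check\mu_n)$ at each stage, and the resulting $\mu$ is symmetric.
\end{proof}

The first consequence is a discretization theorem, at the level of measure classes, for arbitrary locally compact groups (compare \cite{F2,LS}). It also applies to boundaries that are not maximal.

\begin{corollary}\label{cor}
Let $\mu$ be admissible, and let $X$ be an amenable $\mu$-boundary, for instance the Poisson boundary of $\mu$. Let $H$ be a closed subgroup of finite covolume, for instance a lattice or $G$ itself. Then the $H$-space $X$ is the Poisson boundary of an admissible measure on $H$. This measure can be chosen symmetric if $\mu$ is symmetric.
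\end{corollary}

\begin{proof}
The $H$-space $X$ is amenable. By Proposition \ref{nec}, with $X_-$ a point, it is SAT. If $\mu=\check\mu$, the same proposition with $X_-=X$ shows that it is doubly SAT. Apply Theorems \ref{main} and \ref{pair} to $H$.
\end{proof}

For example, let $G$ be a non-elementary hyperbolic group. For every admissible $\mu$, the Gromov boundary with the hitting measure is a $\mu$-boundary \cite{Ka}, and it is amenable \cite{A}. Chawla and Frisch \cite{CF} showed that it can fail to be the Poisson boundary of $\mu$. By Corollary \ref{cor}, it is always the Poisson boundary of some admissible measure.

\begin{corollary}
If $G$ is amenable, then every SAT $G$-space is the Poisson boundary of an admissible measure $\mu$ such that $\check\mu$ has trivial Poisson boundary.
\end{corollary}

\begin{proof}
Apply Theorem \ref{pair} with $X_-$ a point.
\end{proof}

Alpeev \cite{Al} determined the countable groups that carry a measure with a trivial boundary on one side only. The corollary shows that the boundary on the other side can be prescribed.

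\begin{remark}
Two features of Theorem \ref{main} cannot be improved in general. First, $\rho$ itself need not be stationary for any admissible measure. Indeed, for countable $G$, stationarity forces each derivative $dg\rho/d\rho$ to be bounded. Second, one cannot ask for $\mu$ to have finite entropy, even when $X$ is a point. Erschler \cite{E} showed that on some amenable groups every admissible measure of finite entropy has a nontrivial boundary. We do not know an intrinsic description of the boundaries of finitely supported measures.
\end{remark}

\section{Examples}

The groups in this section are countable and amenable. By Theorems \ref{main} and \ref{pair}, deciding whether an action is a Poisson boundary therefore comes down to checking SAT.

\begin{example}
Let $S_\infty$ act on $X=\{0,1\}^\N$ by permuting coordinates. Let $\rho=\bigotimes_k\rho_k$, with $p_k=\rho_k(1)\in(0,1)$. We claim that the following are equivalent.
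\begin{enumerate}
\item $(X,\rho)$ is the Poisson boundary of an admissible measure on $S_\infty$.
\item $(X,\rho)$ is the Poisson boundary of a symmetric admissible measure on $S_\infty$.
\item For every $\delta>0$,
\[
\sum_{p_k<\delta}p_k=\infty\qquad\text{and}\qquad\sum_{p_k>1-\delta}(1-p_k)=\infty .
\]
\end{enumerate}
For instance, (3) holds if $p_{2k}=1-p_{2k-1}=1/(k+1)$. The measures of \cite{BGM} have $p_k\le1/2$. So those actions are boundaries of time dependent walks, by \cite{EG2}, but not of admissible time independent ones.

Suppose that (3) fails, say $\sum_{k\in J}p_k<\infty$, where $J=\{k:p_k<\delta\}$ and $\delta<1/2$. If $J=\N$, then the second sum in (3) is empty, and we exchange the roles of $0$ and $1$. So we may pick $i\notin J$. The set
\[
A=\{x:x_k=0\text{ for all }k\in J\cup\{i\}\}
\]
is non-null. No finite permutation maps $J\cup\{i\}$ into $J$. Hence $g\rho(A)\le1-\delta$ for all $g\in S_\infty$, and the action is not SAT. Thus (1) implies (3).

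Now assume (3). We show that the action is doubly SAT, which gives (2). Let $A_\pm$ be non-null and let $\eps>0$. Choose $n$ and words $a^\pm\in\{0,1\}^n$ whose cylinders $C_\pm$ satisfy $\rho(A_\pm\mid C_\pm)>1-\eps$. Let $0<\delta<1$. By (3) there are pairwise disjoint finite sets $J_i^\pm\subset\{n+1,n+2,\dots\}$, for $1\le i\le n$, such that
\[
r_k:=\rho_k(1-a_i^\pm)<\delta\quad(k\in J_i^\pm),\qquad
R_i^\pm:=\sum_{k\in J_i^\pm}r_k\ge\frac1\delta .
\]
Pick the indices $k_i^\pm\in J_i^\pm$ independently, taking $k$ with probability $r_k/R_i^\pm$. Let $g$ be the product of $n$ disjoint $3$-cycles for which $g\rho$ has the factor $\rho_{k_i^+}$ in place $i$, the factor $\rho_i$ in place $k_i^-$, and the factor $\rho_{k_i^-}$ in place $k_i^+$. The same description holds for $g^{-1}\rho$ with the signs exchanged.

In $g\rho$, replace each of the displaced factors $\rho_{k_i^\pm}$ by the point mass at $a_i^\pm$. This changes the measure by at most $4n\delta$ in norm. Then average over the indices. The result is the product of the point mass at $a^+$, one measure on each block $J=J_i^\pm$, and the original factors elsewhere. Write $\rho_J=\bigotimes_{k\in J}\rho_k$ and $R=R_i^\pm$. The measure on the block $J$ is a convex combination of
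\[
\rho_J^{\,b}=\sum_{k\in J}\frac{r_k}{R}\,\rho_J(\,\cdot\mid x_k=b),\qquad b=0,1 .
\]
For $b=a_i^\pm$ we have $\|\rho_J^{\,b}-\rho_J\|\le2\delta$. For the other value of $b$, the density of $\rho_J^{\,b}$ with respect to $\rho_J$ is $R^{-1}\#\{k\in J:x_k=b\}$. It has mean $1$ and variance at most $1/R$, so $\|\rho_J^{\,b}-\rho_J\|\le\sqrt\delta$. Altogether
\[
\big\|\E\,g\rho-\rho(\,\cdot\mid C_+)\big\|\le8n\sqrt\delta,
\qquad
\big\|\E\,g^{-1}\rho-\rho(\,\cdot\mid C_-)\big\|\le8n\sqrt\delta .
\]
For small $\delta$, some value of $g$ therefore satisfies $g\rho(A_+)+g^{-1}\rho(A_-)>2-3\eps$. This proves the claim.
\end{example}

\begin{example}
Let $G=\bigcup_n\operatorname{Sym}(\{0,1\}^n)$ act on $X=\{0,1\}^\N$ by permuting initial words. This group is locally finite, and its orbit relation is the tail relation $\mathcal R$. We claim that for every ergodic quasi-invariant measure $\rho$ of type III, the space $(X,\rho)$ is the Poisson boundary of a symmetric admissible measure on $G$.

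Let $A_\pm$ be non-null and let $\eps>0$. Choose disjoint non-null sets $B_\pm\subset A_\pm$ such that $C=X\setminus(B_+\cup B_-)$ has measure greater than $1-\eps$. In type III any two non-null sets are Hopf equivalent \cite{HO}. So the full group of $\mathcal R$ contains an element $\gamma$ with
\[
\gamma C=B_+,\qquad\gamma B_+=B_-,\qquad\gamma B_-=C .
\]
We approximate $\gamma$ by an element of $G$. For large $n$, outside a set of measure less than $\eps/2$, both $\gamma x$ and $\gamma^{-1}x$ agree with $x$ beyond the coordinate $n$. Write $x=(u,y)$ with $u\in\{0,1\}^n$. For each $y$, the relation $\gamma(u,y)=(u',y)$ defines a partial injection $u\mapsto u'$. Extend it, measurably in $y$, to a permutation $\pi_y$. After a change affecting a set of points $x$ of measure less than $\eps/2$, we may assume that $\pi_y$ depends on finitely many coordinates of $y$.

Then $g(u,y)=(\pi_yu,y)$ defines an element of $G$, and outside a set of measure less than $\eps$ we have $g=\gamma$ and $g^{-1}=\gamma^{-1}$. Hence $g\rho(A_+)>1-2\eps$ and $g^{-1}\rho(A_-)>1-2\eps$. So the action is doubly SAT, and the claim follows.

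Every ergodic flow other than the translation of $\R$ is the associated flow of a type III transformation \cite{K}. The orbit relation of this transformation is isomorphic to the restriction of $\mathcal R$ to a Borel set \cite{DJK}. Spreading the measure over the saturation of that set does not change the associated flow. Consequently, \emph{every ergodic flow other than the translation of $\R$ is the associated flow of the Poisson boundary of a symmetric random walk on $G$}. In particular, all types III$_\lambda$ with $0\le\lambda\le1$ occur, and the associated flow of a Poisson boundary need not be AT. In contrast, the harmonic measure of a finitely supported admissible walk on a hyperbolic group is never of type III$_0$ \cite{INO}.
\end{example}

\begin{example}
Let $G$ be the group of maps $x\mapsto2^nx+b$, with $n\in\Z$ and $b\in\Z[1/2]$. Let it act on $\R$ with a probability measure $\rho$ whose density is positive and at most $1$. Let $A$ be non-null, let $x_0$ be a density point of $A$, and choose $b_n\in\Z[1/2]$ with $|b_n-x_0|\le2^{-n}$. The maps $g_n(x)=2^{-n}x+b_n$ satisfy $g_n\rho(A)\to1$. So the action is SAT, and it is a Poisson boundary.

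For each $g\in G$, one of $g$ and $g^{-1}$ has slope at least $1$. The corresponding image of $\rho$ has density at most $1$, so it gives mass at most $1/2$ to the interval $[0,1/2]$. Hence the action is not doubly SAT, and it is not the Poisson boundary of any symmetric admissible measure.
\end{example}

\end{document}
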